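\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.76,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\MIC}{MIC}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
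\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fdeg}{fdeg}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mult}{mult}

\title[Growth of the cohomology of flat bundles]{The exact order of growth of the cohomology of flat bundles with bounded irregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be the complement of a normal crossing divisor in a smooth projective variety $X$.
We determine, up to a constant factor, the largest dimension of the de Rham cohomology of a flat bundle on $U$ with rank at most $r$ and irregularity at most $R$.
It is $r+h^0(X,\cO_X(R))$, provided that the non-zero multiplicities of $R$ exceed a fixed threshold, and this proviso cannot be removed.
Hence the polynomial in the cohomological boundedness conjecture of Hu and Teyssier exists in every dimension, and its least possible degree in $R$ is the transcendence degree of $\cO(U)$.
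The main step is a finiteness theorem: along a boundary component where no regular function has a pole, the flat bundles of all ranks together have at most $\dim U-1$ non-zero slopes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

This paper determines how fast the de Rham cohomology of flat bundles on a given variety can grow with their rank and irregularity.

Let $k$ be a field of characteristic $0$.
Let $X$ be a smooth, projective, geometrically connected variety of dimension $n\geq 1$ over $k$, let $D$ be a normal crossing divisor of $X$, and put $U:=X\setminus D$.
A flat bundle $\cE$ on $U$ has $\rk\cE$ slopes along each component of $D$.
Their sum is the multiplicity of that component in the irregularity divisor $\Irr(X,\cE)$.
For an effective divisor $R$ supported on $D$, let $\MIC_r(X,D,R)$ be the category of flat bundles with $\rk \cE\leq r$ and $\Irr(X,\cE)\leq R$.
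We study
$$
b(R,r):=\sup\{\dim H^*(U,\DR\cE)\ :\ \cE\in \MIC_r(X,D,R)\}.
$$

Guided by the moduli spaces expected by Esnault and Langer, Hu and Teyssier \cite{HT22} proved that on a surface, $b(R,r)$ is bounded by a quadratic polynomial in $(R,r)$ which is affine in $r$.
They conjectured the same in dimension $n$, with a polynomial of degree at most $n$ \cite[\S 2.5]{HT22}.
Mochizuki \cite{Mo26} has since shown in every dimension that flat bundles with bounded rank and irregularity form a bounded family, and has deduced that $b(R,r)$ is finite.
For $\ell$-adic local systems in positive characteristic, Hu and Teyssier \cite{HT25} bounded the Betti numbers by the rank times a polynomial of degree $n$ in the highest logarithmic conductor.

These results are upper bounds.
Our main theorem gives matching upper and lower bounds for every pair $(X,D)$, uniformly in $R$ and $r$.
We write $h^0(R)$ for $\dim H^0(X,\cO_X(R))$.

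\begin{thm}\label{main}
There are integers $c,C\geq 1$, depending only on $(X,D)$, such that for every effective divisor $R$ supported on $D$ and every $r\geq 1$,
$$
\max\{r,\ h^0(\lfloor R/2\rfloor)-n\}\ \leq\ b(R,r)\ \leq\ C\,\bigl(r+h^0(R+cR_{\red})\bigr).
$$
If moreover every non-zero multiplicity of $R$ is at least $c$, then
$$
C^{-1}\bigl(r+h^0(R)\bigr)\ \leq\ b(R,r)\ \leq\ C\,\bigl(r+h^0(R)\bigr).
$$
\end{thm}

The last inequality is false without the condition on the multiplicities (Example \ref{ex_small}).
We do not compute $c$ and $C$.

Let $\kappa$ be the transcendence degree of $\cO(U)$ over $k$, that is, the Iitaka dimension of $D$.
Let $\fdeg R$ be the sum of the multiplicities of $R$.

\begin{cor}\label{cor_kappa}
There is a constant $C$ such that $b(R,r)\leq C\,(r+(\fdeg R)^{\kappa})$ for all $R$ and $r$, and $b(mD,1)\geq C^{-1}m^{\kappa}$ for all $m\geq 1$.
\end{cor}

So the conjecture of Hu and Teyssier holds, and the optimal degree in $R$ is $\kappa$.
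When $\kappa=0$, the hypothesis on the irregularity disappears.

\begin{cor}\label{cor_zero}
We have $\cO(U)=k$ if and only if there is a constant $C$ such that $\dim H^*(U,\DR\cE)\leq C\rk\cE$ for every flat bundle $\cE$ on $U$.
\end{cor}

A bound of degree $n$ is the easier part of these statements: it comes from Bernstein's counting argument, which estimates cohomology by volumes of divisors.
However, no estimate in terms of the numerical class of $R$ can be optimal.
Example \ref{ex_serre} gives a pair for which $b(mD,1)$ is bounded, and which degenerates, in a smooth family of pairs, to one for which $b(mD,1)$ has order $m^{n-1}$.
What volumes miss is that many divisors are not the irregularity of any flat bundle of the given rank.
This is the content of our second theorem, on which the first one rests.

\begin{thm}\label{slopes}
Let $E$ be a union of components of $D$ and let $Z$ be a component of $E$.
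Consider all flat bundles on $U$, of all ranks, whose irregularity divisor is supported on $E$.
\begin{enumerate}
\item If some element of $\cO(X\setminus E)$ has a pole along $Z$, their slopes along $Z$ are unbounded.
\item Otherwise, the set of all their non-zero slopes along $Z$ has at most $n-1$ elements.
\end{enumerate}
\end{thm}

The number $n-1$ is optimal (Example \ref{ex_serre}).
Theorem \ref{slopes} may be compared with an observation of Deligne: if $U$ has a normal compactification with boundary of codimension at least $2$, then all its flat bundles are regular singular.

Our main tool is the space of differentials of the second kind whose periods are of type $(0,1)$.
The spectral cover of Mochizuki's wild harmonic bundle \cite{Mo11}, which is also central in \cite{Mo26}, turns the irregular values of a flat bundle into such forms on an alteration of $X$.
We have no control on this alteration.
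We show instead that in the absence of non-constant functions, these forms span a space of dimension at most $n-1$ on every alteration.
For a divisor with flat normal bundle, the use of such forms belongs to the theory of Ueda \cite{Ue} and Neeman \cite{Ne}; see also \cite[\S 8]{Pe}.
Here the polar divisor may have any numerical dimension.
We combine an order-by-order argument in the style of Ueda with the Castelnuovo--de Franchis method as developed by Catanese \cite{Ca}.

The paper is organized as follows.
Section \ref{s_prep} collects background material.
Section \ref{s_count} proves the lower bound and the estimate by volumes.
Section \ref{s_vol} compares volumes with dimensions of spaces of regular functions.
Section \ref{s_forms}, on forms of the second kind, is the heart of the paper.
Theorem \ref{slopes} is proved in Section \ref{s_slopes}.
Theorem \ref{main}, its corollaries and the examples are in Section \ref{s_main}.
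Appendix \ref{s_field} deals with the base field.

\section{Preparations on slopes, Weyl algebras and volumes}\label{s_prep}

The letter $C$ denotes positive constants which may change from line to line.
They never depend on the flat bundle, on $R$ or on $r$.
For $f\in\cO(U)$, we put $\cE^f:=(\cO_U,d+df)$.
Its irregularity divisor is the divisor of poles of $f$.

\subsection{Slopes}
Let $\cE$ be a flat bundle of rank $r$ on $U$ and put $F:=k(X)$.
Let $Z$ be a prime divisor of $X$, with valuation $v_Z$.
Good formal structure holds at the generic point of $Z$ \cite[\S 1.12]{HT22}.
That is, over a finite extension $F_Z'$ of the completion of $F$ at $v_Z$, we have
\begin{equation}\label{formal}
\cE\otimes F'_Z\simeq \bigoplus_{\alpha}\cE^{\varphi_\alpha}\otimes \cR_\alpha ,
\end{equation}
where $\varphi_\alpha\in F_Z'$ and where $\cR_\alpha$ has a lattice stable under the derivations which are logarithmic along $Z$.
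The $\varphi_\alpha$ are the \emph{irregular values}.
The \emph{slopes} $s_1(Z)\geq\dots\geq s_r(Z)$ are the numbers $\max\{0,-v_Z(\varphi_\alpha)\}$, each repeated $\rk\cR_\alpha$ times.
We put $S_j(\cE):=\sum_Z s_j(Z)\,Z$, so that
$$
S_1(\cE)+\dots+S_r(\cE)=\Irr(X,\cE).
$$
If $p:X'\to X$ is another normal crossing compactification of $U$ dominating $X$, then by a theorem of Kedlaya \cite{Ke} (see \cite[\S 2.3]{HT22}),
\begin{equation}\label{kedlaya}
\Irr(X',\cE)\leq p^*\Irr(X,\cE).
\end{equation}

\subsection{Modules over the Weyl algebra}
We refer to \cite{Be} and \cite[Ch.~1]{Bj}.
Let $M$ be a holonomic module over the Weyl algebra $A_d$ in $x_1,\dots,x_d,\partial_1,\dots,\partial_d$.
Applying the operators of total degree at most $m$ to a finite dimensional generating subspace gives a \emph{good filtration} $\Gamma_m$, and
$$
\dim\Gamma_m=e(M)\,m^d/d!+O(m^{d-1}).
$$
The multiplicity $e(M)$ is additive in exact sequences.
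Conversely, suppose that a module has an exhaustive filtration compatible with the total degree, whose terms have dimension at most $e\,m^d/d!+O(m^{d-1})$.
Then it is holonomic of multiplicity at most $e$.
We write $H^*(M)$ for the cohomology of the Koszul complex of $\partial_1,\dots,\partial_d$ on $M$.

\begin{lem}\label{weyl}
\begin{enumerate}
\item For every holonomic $M$, we have $\dim H^*(M)\leq e(M)$.
\item Given finitely many holonomic modules, there is $q\in k[x]$ of degree at most $2$ such that, for each of them, $H^*(M\otimes\cE^q)$ is concentrated in degree $d$ and has dimension at least the rank of $M$ over $k[x]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We argue by induction on $d$, the case $d=0$ being clear.
Let $M_0$ be the submodule of elements killed by a power of $\partial_d$.
By Kashiwara's lemma, $M_0=k[x_d]\otimes\ker\partial_d$.
So $\ker\partial_d$ is holonomic over $A_{d-1}$ with multiplicity $e(M_0)$, and $\partial_d$ is surjective on $M_0$.
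On $M/M_0$, the operator $\partial_d$ is injective and has the same cokernel as on $M$.
A good filtration $\Gamma$ of $M/M_0$ induces on this cokernel a filtration whose terms have dimension at most $\dim\Gamma_m-\dim\Gamma_{m-1}$.
As $\dim\Gamma_m$ is eventually a polynomial, the cokernel is holonomic with multiplicity at most $e(M/M_0)$.
We conclude by applying the induction hypothesis to the kernel and the cokernel.

(2) The support of $\operatorname{gr}M$ is a cone of dimension at most $d$ in the space of pairs $(x,\xi)$.
Let $Q$ be a symmetric matrix.
For $(x,\xi)\neq 0$, the equation $\xi+Qx=0$ has no solution $Q$ if $x=0$, and imposes $d$ independent conditions on $Q$ otherwise.
So for general $Q$, the plane $\xi+Qx=0$ meets the cone only at the origin.
Then $M$ is finitely generated over the commutative polynomial ring generated by the $\partial_i+(Qx)_i$.
Comparing Hilbert polynomials shows that its rank over this ring is $e(M)$.

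Put $q=\frac12\,{}^txQx+\sum \ell_ix_i$.
Then $H^*(M\otimes\cE^q)$ is the Koszul cohomology of this module at the point $-\ell$.
For general $\ell$, it is concentrated in degree $d$ and has dimension $e(M)$.
Finally, $\rho$ elements of $\Gamma_0$ which are independent over $k[x]$ give $\dim\Gamma_m\geq\rho\binom{m+d}{d}$, so that $e(M)\geq\rho$.
\end{proof}

\subsection{Volumes}
Here $k=\bC$.
For an $\bR$-divisor $L$ of $X$, let $H^0(L)\subset F$ consist of $0$ and of the functions $f$ with $\divi f+L\geq 0$.
Put $\vol(L):=\limsup n!\,h^0(mL)/m^n$.
We call $L$ \emph{movable} if its class lies in the closed convex cone spanned by the linear systems without fixed component.
We use the following facts.
\begin{enumerate}
\item[(V1)] The volume is a continuous function of the numerical class, homogeneous of degree $n$.
It is invariant under birational pull-back and does not decrease when an effective divisor is added.
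It equals $L^n$ if $L$ is nef.
For integral $L$, the $\limsup$ is a limit.
See \cite[\S 2.2.C, 11.4.7]{La}.
\item[(V2)] (Fujita) If $L$ is a big $\bQ$-divisor and $\varepsilon>0$, there are a smooth modification $p:X'\to X$ and an ample $\bQ$-divisor $L'$ such that the class $p^*L-L'$ is effective and $L'^n\geq\vol(L)-\varepsilon$ \cite[11.4.4]{La}.
\item[(V3)] (Siu) If $L$ and $M$ are nef $\bQ$-divisors with $L^n>n\,L^{n-1}\cdot M$, then $L-M$ is big \cite[2.2.15]{La}.
\item[(V4)] (Nakayama) If $A$ is ample and $T\geq 0$, the positive part of the $\sigma$-decomposition of $A+T$ has the form $A+T'$ with $0\leq T'\leq T$.
It is movable and has the same volume as $A+T$ \cite[III.1]{Na}.
\end{enumerate}

\section{Two applications of Bernstein's multiplicity}\label{s_count}

\subsection{The lower bound}

\begin{prop}\label{lower}
Let $T$ be an effective divisor supported on $D$.
Then there is $f\in H^0(X,\cO_X(2T))$ with $\dim H^*(U,\DR\cE^f)\geq h^0(T)-n$.
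In particular, $b(2T,1)\geq h^0(T)-n$.
\end{prop}

\begin{proof}
Let $1,f_1,\dots,f_N$ be a basis of $H^0(X,\cO_X(T))$.
We may assume $N\geq 1$.
Let $W\subset\bA^N$ be the closure of the image of $U$ under $(f_1,\dots,f_N)$, and put $d:=\dim W$.
As $W$ lies in no hyperplane, $\deg W\geq N-d+1\geq h^0(T)-n$.
Composing with a general linear projection gives a map $g:U\to\bA^d$ whose geometric generic fibre has at least $\deg W$ connected components.

The cohomology modules $M^i$ of $g_+\cO_U$ are holonomic, and their generic ranks are the de Rham Betti numbers of this fibre.
Choose $q$ for these modules as in Lemma \ref{weyl}(2), and put $f:=q\circ g$.
The Leray spectral sequence of $g$ and $\cE^f$ has a single non-zero column.
Hence
$$
\dim H^*(U,\DR\cE^f)=\sum_i\dim H^d(M^i\otimes\cE^q)\geq\deg W. \qedhere
$$
\end{proof}

\subsection{A numerical upper bound}
From here to the end of Section \ref{s_slopes}, we assume $k=\bC$.

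\begin{prop}\label{numerical}
There are an effective divisor $A$ and a constant $C$ such that every flat bundle $\cE$ on $U$ satisfies
$$
\dim H^*(U,\DR\cE)\leq C\sum_{j=1}^{\rk\cE}\vol\bigl(A+S_j(\cE)\bigr).
$$
\end{prop}

\begin{proof}
By the Mayer--Vietoris spectral sequence of a finite cover, it suffices to bound the cohomology of $\cE$ on a fixed affine open set $V\subset U$ with \'etale coordinates $x_1,\dots,x_n$.
The direct image of $\cE|_V$ on $\bA^n$ is the holonomic $A_n$-module $M=\Gamma(V,\cE)$.
By Lemma \ref{weyl}(1), it suffices to bound $e(M)$.
Let $\Gamma$ be a good filtration of $M$ and put $r:=\rk\cE$.

Let $H$ be the sum of the prime divisors of $X$ which do not meet $V$.
Choose $a\geq 0$ such that for each component $Z$ of $H$, with uniformizer $\varpi$, the functions $\varpi^ax_i$ are regular and the derivations $\varpi^a\partial_i$ are logarithmic at the generic point of $Z$.
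Put $A:=aH$. It does not depend on $\cE$.

Fix such a $Z$.
Let $\epsilon_1,\dots,\epsilon_r$ be a basis of $\cE\otimes F'_Z$ made of bases of the lattices in \eqref{formal}, ordered by decreasing slope.
The operators $x_i$ and $\partial_i$ preserve each summand of \eqref{formal}.
On a summand of slope $s$, they lower the minimal valuation of the coordinates by at most $a+s$.
Hence
\begin{equation}\label{coordinates}
v_Z(u_j)\geq -m\,(a+s_j(Z))-O(1)\qquad\text{for } u=\textstyle\sum u_j\epsilon_j\in\Gamma_m,
\end{equation}
where $O(1)$ is independent of $m$ and $u$.

Choose an $F$-basis $e_1,\dots,e_r$ of the generic fibre of $\cE$ such that $\epsilon_1,\dots,\epsilon_{j-1},e_j,\dots,e_r$ is a basis of $\cE\otimes F_Z'$ for all $j$ and all $Z\subset H$.
A general constant change of any given basis has this property.
Suppose that $u\in\Gamma_m$ has the form $f_je_j+\dots+f_re_r$.
Then $f_j$ is a fixed $F'_Z$-linear combination of $u_j,\dots,u_r$, so it satisfies the bound given for $u_j$ in \eqref{coordinates}.
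Since $u$ is regular on $V$, the poles of $f_j$ on $V$ are bounded independently of $m$ and $u$.
So there is an effective divisor $B$, depending on $\cE$ but not on $m$, such that
$$
\dim\Gamma_m\leq\sum_{j=1}^r h^0\bigl(m(A+S_j(\cE))+B\bigr).
$$
By continuity of the volume, $e(M)\leq\sum_j\vol(A+S_j(\cE))$.
\end{proof}

\section{From volumes to regular functions}\label{s_vol}

\subsection{Summing volumes}
Fix an ample divisor $A$ and put $\deg L:=L\cdot A^{n-1}$.
The next lemma is a form of the reverse Khovanskii--Teissier inequality; compare \cite{LX}.

\begin{lem}\label{reverse}
If $L$ is big and $M$ is movable, then $\vol(L)\deg M\leq\vol(L+M)\deg L$.
\end{lem}

\begin{proof}
By continuity, we may assume that $L$ and $M$ are rational and that a multiple of $M$ has no fixed component.
Take $p$ and $L'$ as in (V2).
After blowing up further, $L'$ is nef and there is a nef $M'$ such that $p^*M-M'$ is effective and $p$-exceptional.
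If $t>0$ is rational and $nt\,L'^{n-1}\cdot M'<L'^n$, then $L'-tM'$ is big by (V3).
Intersecting it with $(p^*A)^{n-1}$ gives $t\deg M\leq\deg L$.
Therefore
$$
L'^n\deg M\leq n\,(L'^{n-1}\cdot M')\deg L\leq (L'+M')^n\deg L\leq\vol(L+M)\deg L.
$$
It remains to let $\varepsilon$ tend to $0$.
\end{proof}

\begin{prop}\label{superadditive}
There is a constant $C$ such that for every $r\geq 1$ and all effective $\bR$-divisors $T_1,\dots,T_r$ supported on $D$,
$$
\sum_{j=1}^r\vol(A+T_j)\leq C\,\bigl(r+\vol(A+T_1+\dots+T_r)\bigr).
$$
\end{prop}

\begin{proof}
Let $\mathcal I$ be the collection of those sets of components of $D$ which are the support of a non-zero effective movable $\bR$-divisor.
For $I\in\mathcal I$, fix such a divisor $M_I$ with multiplicities at most $1$.
For $T\geq 0$ supported on $D$, put
$$
\tau(T):=\max_{I\in\mathcal I}\ \min_{Z\in I}\ \mult_Z T,
$$
and $\tau:=0$ if $\mathcal I$ is empty.
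The function $\tau$ is continuous, homogeneous and non-decreasing.
With $T'$ as in (V4), we claim that
\begin{equation}\label{tau}
\deg(A+T')\leq C\,(1+\tau(T)).
\end{equation}
Otherwise, there is a sequence along which $\deg T'\to\infty$ and $\tau(T')/\deg T'\to 0$.
A limit point $M$ of $T'/\deg T'$ is non-zero, effective and movable, and $\tau(M)=0$.
This is absurd, since the support of $M$ belongs to $\mathcal I$.

By \eqref{tau}, the indices $j$ with $\tau(T_j)\leq 1$ contribute at most $Cr$ to the sum.
Suppose that there are other indices.
Put $T:=\sum T_j$ and choose $I$ with $\tau(T)M_I\leq T$.
If $\tau(T_j)>1$, apply Lemma \ref{reverse} to $L=A+T_j'$ and $M=\tau(T)M_I$.
Together with \eqref{tau}, it gives
$$
\vol(A+T_j)\leq C\,\frac{\tau(T_j)}{\tau(T)}\,\vol(A+2T).
$$
We conclude because $\sum_j\tau(T_j)\leq|\mathcal I|\,\tau(T)$ and $\vol(A+2T)\leq 2^n\vol(A+T)$.
\end{proof}

\subsection{Volumes and sections}

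\begin{lem}\label{frobenius}
There is a divisor $B$ such that $\vol(L)\leq n!\,h^0(L+B)$ for every integral divisor $L$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_n$ be a transcendence basis of $F$ and put $\Omega:=\bigwedge dx_i/x_i$.
Let $G$ be the sum of the divisors of zeros of the $x_i$ and of the divisor of poles of $\Omega$.
Put $B:=G+\divi\Omega$.

Given $L$, spread out these data over a finitely generated ring.
Let $X_0$ be a general closed fibre, of characteristic $p$, so that $h^0(X_0,L+B)=h^0(X,L+B)$.
Let $q=p^e$.
Every $f\in H^0(X_0,qL)$ can be written uniquely as $\sum f_\alpha^q\,x^\alpha$ with $0\leq\alpha_i<q$.
The form $fx^{-\alpha}\Omega$ is a section of $\omega_{X_0}(q(L+G))$.
Its image under the $e$-th power of the Cartier operator is $f_\alpha\Omega$, which is therefore a section of $\omega_{X_0}(L+G)$.
So $f_\alpha\in H^0(X_0,L+B)$.
By semicontinuity,
$$
h^0(X,qL)\leq h^0(X_0,qL)\leq q^n\,h^0(X,L+B).
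$$
We let $q$ tend to infinity and use (V1).
\end{proof}

\subsection{Vertical divisors}\label{ss_vertical}
Let $E$ be any reduced divisor of $X$, possibly empty, and let $K$ be the fraction field of $\cO(X\setminus E)$.
Since $\cO(X\setminus E)$ is integrally closed in $F$, the field $K$ is algebraically closed in $F$.
We say that $(X,E)$ is \emph{prepared} if the inclusion $K\subset F$ comes from a morphism $\pi:X\to Y$ onto a projective variety.
As $K$ is generated by finitely many elements of $\cO(X\setminus E)$, every pair becomes prepared after blowing up above $E$.

Assume that $(X,E)$ is prepared.
The general fibres $X_y$ of $\pi$ are smooth and connected.
A prime divisor $Z$ is \emph{horizontal} if it dominates $Y$, that is, if $v_Z$ is trivial on $K$.
It is \emph{vertical} otherwise.
From the definition of $K$, we get:
\begin{equation}\label{kill}
\text{every vertical $Z\not\subset E$ lies in the zero locus of a non-zero element of $\cO(X\setminus E)$.}
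\end{equation}

\begin{lem}\label{fibre}
For very general $y\in Y$, we have $\cO(X_y\setminus E)=\bC$.
\end{lem}

\begin{proof}
Let $f$ be a function on the generic fibre $X_K$ which is regular outside $E$.
By \eqref{kill}, we have $gf\in\cO(X\setminus E)$ for some non-zero $g\in\cO(X\setminus E)$.
So $f\in K$.
Thus $h^0(X_K,mE)=1$ for all $m\geq 0$, and the same holds on a very general fibre.
\end{proof}

\begin{lem}\label{wronskian}
For every divisor $B$, there are $e_1,\dots,e_N\in F$ and an integer $c\geq 0$ such that, for every effective divisor $T$ supported on the vertical components of $E$,
$$
H^0(T+B)\subset\sum_{i=1}^N H^0(T+cE)\,e_i .
$$
\end{lem}

\begin{proof}
All the spaces $H^0(T+B)$ lie in the finite dimensional $K$-vector space $H^0(X_K,B)\subset F$.
Let $e_1,\dots,e_N$ be a basis of it.
The field $K$ is the field of constants of the $K$-derivations of $F$.
By the generalized Wronskian criterion \cite[II.1]{Ko}, the iterated $K$-derivatives of the vector $(e_1,\dots,e_N)$ therefore span $F^N$.
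So there are $K$-linear differential operators $\Delta_i$ on $F$ with $\Delta_i(e_j)=\delta_{ij}$.
Every $f\in H^0(T+B)$ is then $\sum\Delta_i(f)\,e_i$, with $\Delta_i(f)\in K$.

Away from a fixed finite set of prime divisors, both $f$ and the $\Delta_i$ are regular.
Along each divisor in this set, $\Delta_i$ lowers the valuation by a bounded amount.
Hence $\Delta_i(f)\in H^0(T+B')$, with $B'$ independent of $T$ and $f$.
Elements of $K$ have no horizontal poles.
So \eqref{kill} provides a fixed non-zero $g\in\cO(X\setminus E)$ such that the $g\Delta_i(f)$ have no poles outside $E$.
They lie in $H^0(T+cE)$ for a fixed $c$, and it remains to replace $e_i$ by $e_i/g$.
\end{proof}

\section{Normalized forms of the second kind}\label{s_forms}

In this section, $X$ is a smooth connected complex projective variety of dimension $n\geq 1$ and $E$ is any reduced divisor.
We use the analytic topology and GAGA.
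When $X$ is blown up, $E$ is replaced by its reduced inverse image.

\subsection{Polar parts}
A meromorphic $1$-form $\omega$ is \emph{of the second kind} if it is locally the differential of a meromorphic function $t$.
The local primitives differ by constants, so they define a class $[\omega]\in H^1(X,\bC)$.

\begin{defin}
A form of the second kind is \emph{normalized} if its class is of type $(0,1)$.
We denote by $\cN(X,E)$ the space of normalized forms which are holomorphic outside $E$.
\end{defin}

Normalized forms pull back to normalized forms under morphisms whose image is not contained in $E$.
By the Hodge decomposition,
\begin{equation}\label{hodge}
\text{a holomorphic $1$-form on a projective manifold with class of type $(0,1)$ is zero.}
\end{equation}

\begin{lem}\label{polar}
Taking the polar part of local primitives gives an isomorphism $\cN(X,E)\to H^0(X,\cO_X(*E)/\cO_X)$.
\end{lem}

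\begin{proof}
The map is injective by \eqref{hodge}.
Local lifts of a section of $\cO_X(*E)/\cO_X$ differ by a cocycle of $\cO_X$.
Since $H^{0,1}\to H^1(X,\cO_X)$ is bijective, the lifts can be corrected by holomorphic functions so that this cocycle is constant and of type $(0,1)$.
Their differentials then glue.
\end{proof}

\subsection{A criterion for bigness}

\begin{prop}\label{big}
If $\omega_1,\dots,\omega_n\in\cN(X,E)$ satisfy $\omega_1\wedge\dots\wedge\omega_n\neq 0$, then $E$ is big.
\end{prop}

\begin{proof}
Let $t_i$ be a local primitive of $\omega_i$ and let $\eta_i:\pi_1(X)\to\bC$ be its periods.
The fractional ideal $(1,t_1,\dots,t_n)$ is globally defined.
After blowing up above $E$, it equals $\cO_X(P)$, where $P$ is effective with simple normal crossing support contained in $E$.
By \eqref{hodge}, $P\neq 0$.
Bigness can be checked on an alteration.
So by Kawamata's covering lemma \cite[4.1.12]{La}, we may assume that $P=NG$, where $N\geq 1$ and $G$ is reduced with simple normal crossings.

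The section $1$ of $\cO_X(P)$ vanishes on $G$.
Hence the $t_i$ induce global sections of $\cO_X(P)|_G$ without common zero.
They define a morphism $g:G\to\bP^{n-1}$ with $g^*\cO(1)=\cO_X(P)|_G$.
In particular $P$ is nef.
If $g$ is surjective, then $P^n>0$ and we are done.
We assume that $e:=\dim g(G)\leq n-2$ and derive a contradiction.

\emph{Coordinates along a general fibre of $g$.}
Take a general point of an $e$-dimensional component of $g(G)$.
After a linear change of the $t_i$, it has a neighbourhood $\Delta$ in $g(G)$ on which $t_1\neq 0$ and which is identified with a polydisc by
$$
y=(y_2,\dots,y_{e+1}):=(t_2/t_1,\dots,t_{e+1}/t_1).
$$
By generic smoothness, we may assume that all components of $G$ and all their intersections are smooth over $\Delta$.
Let $G_0$ be a connected component of $g^{-1}(\Delta)$.
Then $G_0\to\Delta$ is proper and topologically trivial.
So the universal cover $\widetilde G$ of $G_0$ has connected fibres over $\Delta$.

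We work with germs of functions of $X$ along $\widetilde G$, that is, with sections of the inverse image of the sheaf $\cO_X(*G)$ on $\widetilde G$.
The $t_i$ are such germs, and $\gamma^*t_i=t_i+\eta_i(\gamma)$ for $\gamma\in\pi_1(G_0)$.
The germ $1/t_1$ has divisor $N\widetilde G$.
As $\widetilde G$ is simply connected, $1/t_1=z^N$, where $z$ is a reduced equation of $\widetilde G$.
We have
$$
\gamma^*z=\chi(\gamma)\,z\,(1+\eta_1(\gamma)z^N)^{-1/N}
$$
for a character $\chi$ of order dividing $N$.
Put $\Pi:=\ker\chi$.

In the variables $(z,y)$, we have
$$
\frac{\partial}{\partial t_1}=-z^N\Bigl(\frac zN\,\partial_z+\sum y_i\partial_{y_i}\Bigr),\qquad
\frac{\partial}{\partial t_i}=z^N\partial_{y_i}\quad(2\leq i\leq e+1).
$$
So the derivation $\partial_\gamma:=\sum_{i\leq e+1}\eta_i(\gamma)\,\partial/\partial t_i$ of $\cO(\Delta)(\!(z)\!)$ strictly increases the $z$-adic order.
By Taylor's formula, for $\gamma\in\Pi$ and $\Phi\in\cO(\Delta)[z,z^{-1}]$, the germ $\gamma^*\Phi(z,y)$ has Laurent expansion $\exp(\partial_\gamma)\Phi$.

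\emph{A best approximation of $t_n$.}
For $\Phi\in\cO(\Delta)[z,z^{-1}]$, put $h:=t_n-\Phi(z,y)$.
Since $n\geq e+2$, the form
$$
dz\wedge dy_2\wedge\dots\wedge dy_{e+1}\wedge dh=dz\wedge dy_2\wedge\dots\wedge dy_{e+1}\wedge dt_n
$$
is non-zero, and it does not depend on $\Phi$.
If $z^{-a}h$ is holomorphic, this form is divisible by $z^a$.
So such integers $a$ are bounded above independently of $\Phi$.
The choice $\Phi=0$, $a=-N$ is admissible.
We can thus choose $(\Phi,a)$ with $z^{-a}h$ holomorphic and $a$ maximal.
Let $h_0$ be the restriction of $z^{-a}h$ to $\widetilde G$.

For $\gamma\in\Pi$, we have
$$
\gamma^*h-h=\eta_n(\gamma)-(\exp(\partial_\gamma)-1)\Phi=\Bigl(1+\frac{\partial_\gamma}{2!}+\frac{\partial_\gamma^2}{3!}+\cdots\Bigr)\bigl(\eta_n(\gamma)-\partial_\gamma\Phi\bigr).
$$
The left-hand side is divisible by $z^a$.
The operator on the right preserves the order and the leading term of a Laurent series.
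So $\gamma^*h-h$ and $\eta_n(\gamma)-\partial_\gamma\Phi$ have the same coefficient of $z^a$, and the latter is linear in the $\eta_i(\gamma)$.
Since $\gamma^*z/z=1$ on $\widetilde G$, we obtain functions $\lambda_i\in\cO(\Delta)$, independent of $\gamma$, such that
\begin{equation}\label{periods}
\gamma^*h_0-h_0=\sum_{i=1}^n\lambda_i(y)\,\eta_i(\gamma)\qquad(\gamma\in\Pi).
\end{equation}

Fix $y\in\Delta$.
The fibre of $\widetilde G/\Pi$ over $y$ is a finite union of smooth projective varieties.
By \eqref{periods}, $dh_0$ descends on each of them to a holomorphic $1$-form, whose class is the pull-back of $\sum\lambda_i(y)[\omega_i]\in H^{0,1}(X)$.
This form vanishes by \eqref{hodge}.
Thus $h_0$ is constant on the connected fibres of $\widetilde G\to\Delta$.
As this map has local holomorphic sections, $h_0=\psi(y)$ with $\psi\in\cO(\Delta)$.
But then $h-\psi(y)z^a$ is divisible by $z^{a+1}$, which contradicts the maximality of $a$.
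\end{proof}

\subsection{Finiteness of normalized forms}

\begin{prop}\label{nofunctions}
If $\cO(X\setminus E)=\bC$, then $\dim\cN(X,E)\leq n-1$.
\end{prop}

\begin{proof}
The divisor $E$ is not big.
By Proposition \ref{big}, it suffices to show that elements of $\cN(X,E)$ which are independent over $\bC$ are independent over $\bC(X)$.
Let $\omega_0,\dots,\omega_m$ be a counterexample with $m$ minimal.
Then $m\geq 1$, $\omega_1\wedge\dots\wedge\omega_m\neq 0$ and
$$
\omega_0=f_1\omega_1+\dots+f_m\omega_m,\qquad f_i\in\bC(X).
$$
The functions $1,f_1,\dots,f_m$ are independent over $\bC$, since otherwise regrouping terms would give a shorter relation.
Differentiating gives $\sum df_i\wedge\omega_i=0$.
Hence each $df_i$ lies in the $\bC(X)$-span of $\omega_1,\dots,\omega_m$.

After blowing up $X$, there is a morphism $q:X\to Y$ with connected fibres, where $Y$ is smooth and projective and $\bC(Y)$ is the algebraic closure of $\bC(f_1,\dots,f_m)$ in $\bC(X)$.
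For general $y$, the kernel of $H^1(X,\bC)\to H^1(X_y,\bC)$ is $q^*H^1(Y,\bC)$, by the universal property of the Albanese variety.
The form $\omega_0-\sum f_i(y)\omega_i$ vanishes on $X_y$.
So $[\omega_0]-\sum f_i(y)[\omega_i]$ lies in $q^*H^1(Y,\bC)$ for general $y$.
By the independence of $1,f_1,\dots,f_m$, each $[\omega_i]$ is the pull-back of a class $\eta_i$ of $Y$, necessarily of type $(0,1)$.

Let $\pi_1(Y)$ act on $\bC^m\subset\bP^m$ by the translations $(\eta_1,\dots,\eta_m)$.
Let $Q\to Y$ be the associated flat $\bP^m$-bundle, which is projective, and let $Q_\infty$ be its hyperplane at infinity.
The differentials of the coordinates of $\bC^m$ are elements $\omega'_1,\dots,\omega'_m$ of $\cN(Q,Q_\infty)$.
The map $q$ and the primitives of $\omega_1,\dots,\omega_m$ define a meromorphic, hence rational, map $X\dashrightarrow Q$.
It restricts to a morphism $X\setminus E\to Q\setminus Q_\infty$, and it pulls $\omega_i'$ back to $\omega_i$.

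This map has generic rank $m$, because the $df_i$ lie in the span of the $\omega_i$.
So the closure $W$ of its image has dimension $m$, and $\omega_1'\wedge\dots\wedge\omega_m'\neq 0$ on $W$.
By Proposition \ref{big}, the inverse image of $Q_\infty$ on a resolution of $W$ is big.
Thus the normalization of $W\setminus Q_\infty$ carries a non-constant regular function.
This normalization is dominated by $X\setminus E$, which is a contradiction.
\end{proof}

\begin{thm}\label{orders}
Let $Z$ be a component of $E$ along which no element of $\cO(X\setminus E)$ has a pole.
Then the forms without pole along $Z$ have codimension at most $n-1$ in $\cN(X,E)$.
In particular, the global sections of $\cO_X(*E)/\cO_X$ have at most $n-1$ distinct positive pole orders along $Z$.
\end{thm}

\begin{proof}
We may assume that $(X,E)$ is prepared, and we use the notation of \S\ref{ss_vertical}.
The kernel of $H^1(X,\bC)\to H^1(X_y,\bC)$ does not depend on the general point $y$.
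Let $\cN_0\subset\cN(X,E)$ consist of the forms whose class lies in this kernel.
For very general $y$, such a form restricts to the differential of an element of $\cO(X_y\setminus E)$, hence to zero by Lemma \ref{fibre}.
So $\cN_0$ is the kernel of the restriction to any very general fibre.
By Proposition \ref{nofunctions}, it has codimension at most $n-1$; the codimension is $0$ if the fibres are points.
Moreover, its elements have no horizontal poles, since such a pole would persist on a general fibre.

It remains to show that no $\omega\in\cN_0$ has a pole along $Z$.
Suppose that one does, and let $t$ be a local primitive.
After blowing up above the polar locus of $\omega$, the fractional ideal $(1,t)$ equals $\cO_X(P)$.
The divisor $P$ is effective, is supported on vertical components of $E$, and contains $Z$.
It is nef, because $t$ trivializes $\cO_X(P)$ on the support of $P$.

Let $H$ be very ample and put $B:=K_X+(n+1)H$.
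By Kodaira vanishing and Castelnuovo--Mumford regularity, $mP+B$ is base point free for every $m\geq 0$.
So the spaces $H^0(mP+B)$ contain functions with poles of unbounded order along $Z$.
By Lemma \ref{wronskian}, all these functions lie in one finitely generated $\cO(X\setminus E)$-submodule of $\bC(X)$.
This contradicts the assumption on $Z$.

The last assertion follows from Lemma \ref{polar}, since sections with distinct positive pole orders along $Z$ are independent modulo the sections without pole along $Z$.
\end{proof}

\section{Finiteness of slopes}\label{s_slopes}

\subsection{Globalizing the irregular values}
The following theorem is due to Mochizuki \cite{Mo11}.
It combines the existence of pluri-harmonic metrics on semisimple flat bundles \cite[Ch.~16]{Mo11} with the computation of the irregular values of the prolongation of a wild harmonic bundle \cite[\S 7.4]{Mo11}.
See \cite[\S 1.3]{Mo26} for this formulation.

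\begin{thm}\label{mochizuki}
Assume that $D$ has simple normal crossings, and let $\cE$ be a flat bundle on $U$.
There is a closed algebraic subset $\Sigma\subset T^*U$, finite over $U$ and with Lagrangian irreducible components, which has the following property.
Near a general point of a component $Z$ of $D$, after a cover ramified along $Z$, every branch of $\Sigma$ has the form $\frac12 d\varphi+\lambda$, where $\varphi$ is an irregular value of $\cE$ along $Z$ and $\lambda$ has bounded coefficients in a logarithmic frame.
Every irregular value occurs.
\end{thm}

The set $\Sigma$ is the spectral cover of the Higgs field of the harmonic bundle attached to the semisimplification of $\cE$.

\begin{prop}\label{global}
Assume that $D$ has simple normal crossings.
Let $E$ be a union of components of $D$ which supports $\Irr(X,\cE)$, and let $Z$ be a component of $E$.
Then there are a generically finite surjection $\rho:X'\to X$, with $X'$ smooth, connected and projective, a prime divisor $Z'$ dominating $Z$, and an integer $e\geq 1$, with the following property.
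For every slope $s>0$ of $\cE$ along $Z$, some global section of $\cO_{X'}(*\rho^{-1}E)/\cO_{X'}$ has a pole of order exactly $es$ along $Z'$.
\end{prop}

\begin{proof}
Take a finite Galois extension of $\bC(X)$ containing the function fields of the components of $\Sigma$.
Let $\rho:X'\to X$ be a smooth projective model of it such that $\rho^{-1}D$ has simple normal crossings.
Let $Z'$ be a prime divisor dominating $Z$, with ramification index $e$.
The branches of $\Sigma$ become rational $1$-forms $\theta_j$ on $X'$.
They are closed because $\Sigma$ is Lagrangian.

Fix a local frame of $\Omega^1_X(\log D)$, and consider the coefficients of the $\theta_j$ on one of its vectors.
Their elementary symmetric functions are rational functions on $X$.
By Theorem \ref{mochizuki}, they are regular in codimension one on $X\setminus E$, hence regular there.
So the coefficients are integral over $\cO_X$, and the $\theta_j$ are logarithmic forms on $X'\setminus\rho^{-1}E$.

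A closed meromorphic $1$-form with poles on a normal crossing divisor $x_1\cdots x_l=0$ is locally $dt+\sum a_i\,dx_i/x_i$, with $t$ meromorphic and $a_i\in\bC$.
The class of $t$ modulo holomorphic functions depends on no choice.
Along each component of the divisor, the pole order of $t$ is that of the form in a logarithmic frame.
Thus $\theta_j$ defines a global section of $\cO_{X'}(*\rho^{-1}E)/\cO_{X'}$.
At a general point of $Z'$, logarithmic frames of $X$ pull back to logarithmic frames of $X'$.
So by Theorem \ref{mochizuki}, the pole orders of these sections along $Z'$ are the slopes of $\cE$ along $Z$ multiplied by $e$.
\end{proof}

\subsection{Proof of Theorem \ref{slopes}}
If $f\in\cO(X\setminus E)$ has a pole along $Z$, the bundles $\cE^{f^m}$ prove (1).

For (2), we may assume that $k=\bC$ by Appendix \ref{s_field}, and that $D$ has simple normal crossings by \eqref{kedlaya}.
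Suppose that $n$ distinct non-zero slopes occur along $Z$.
Taking a direct sum, we may assume that they occur in a single flat bundle, to which we apply Proposition \ref{global}.
The ring $\cO(X'\setminus\rho^{-1}E)$ is integral over $\cO(X\setminus E)$, since the characteristic polynomials of its elements have coefficients which are regular in codimension one.
So none of its elements has a pole along $Z'$.
Yet the global sections of $\cO_{X'}(*\rho^{-1}E)/\cO_{X'}$ have $n$ distinct positive pole orders along $Z'$.
This contradicts Theorem \ref{orders}.
\qed

\section{The order of growth of de Rham cohomology}\label{s_main}

\subsection{Proof of the main theorem}
The field $k$ is again arbitrary of characteristic $0$.

\begin{prop}\label{upper}
There are integers $c_0,C\geq 1$ such that for every effective divisor $R$ supported on $D$ and every $r\geq 1$,
$$
b(R,r)\leq C\,\bigl(r+h^0(\lfloor R/8\rfloor+c_0R_{\red})\bigr).
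$$
\end{prop}

\begin{proof}
By Appendix \ref{s_field}, we may assume $k=\bC$.
There are finitely many possibilities for $E:=R_{\red}$, so we may fix it.
Choose a modification $p:X'\to X$, isomorphic over $U$, such that $p^{-1}D$ has simple normal crossings and $(X',p^{-1}E)$ is prepared.
We have
$$
\lfloor p^*R/8\rfloor+c_0(p^*R)_{\red}\leq p^*\bigl(\lfloor R/8\rfloor+(c_0+1)E\bigr).
$$
In view of \eqref{kedlaya}, we may therefore replace $X$ by $X'$.

Let $\cE\in\MIC_r(X,D,R)$.
Let $T_j$ and $R^v$ be the vertical parts of $S_j(\cE)$ and $R$, so that $\sum T_j\leq R^v$.
No element of $\cO(X\setminus E)$ has a pole along a horizontal divisor.
By Theorem \ref{slopes}, there is thus a constant $c_1$, independent of $\cE$, $R$ and $r$, such that
$$
S_j(\cE)\leq T_j+c_1E\qquad\text{for all } j.
$$
Let $A$ be as in Proposition \ref{numerical}, and choose an ample divisor $A'\geq A+c_1E$.
Propositions \ref{numerical} and \ref{superadditive} give
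$$
\dim H^*(U,\DR\cE)\leq C\sum_j\vol(A'+T_j)\leq C\,\bigl(r+\vol(A'+R^v)\bigr).
$$
Put $T:=\lfloor R^v/8\rfloor$, so that $A'+R^v\leq 8(A'+E+T)$.
By Lemmas \ref{frobenius} and \ref{wronskian}, there are a divisor $B$ and an integer $c_0$, independent of $T$, such that
$$
\vol(A'+R^v)\leq 8^n\,n!\,h^0(T+B)\leq C\,h^0(T+c_0E).
$$
Since $T\leq\lfloor R/8\rfloor$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $c:=4c_0$.
The trivial bundle shows that $b(R,r)\geq r$.
So the first assertion follows from Propositions \ref{lower} and \ref{upper}.

Assume that $R\geq cR_{\red}$.
Then $\lfloor R/4\rfloor+c_0R_{\red}\leq\lfloor R/2\rfloor$.
In particular, Proposition \ref{upper} gives $b(R,r)\leq C(r+h^0(R))$.
For the converse, we apply Proposition \ref{lower} to $R$, then Proposition \ref{upper} to $2R$, then Proposition \ref{lower} to $\lfloor R/2\rfloor$:
$$
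h^0(R)-n\leq b(2R,1)\leq C\,\bigl(1+h^0(\lfloor R/2\rfloor)\bigr)\leq C\,\bigl(1+n+b(R,1)\bigr).
$$
As $b(R,r)\geq\max\{r,b(R,1)\}$, we get $r+h^0(R)\leq C\,b(R,r)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_kappa} and \ref{cor_zero}]
By Iitaka's theorem \cite[2.1.38]{La}, we have $C^{-1}m^\kappa\leq h^0(mD)\leq Cm^\kappa$ for $m\geq 1$.
Since $R+cR_{\red}\leq(c+1)(\fdeg R)D$, Corollary \ref{cor_kappa} follows from Theorem \ref{main}.
We have $\cO(U)=k$ if and only if $\kappa=0$.
In that case the upper bound does not depend on $R$.
Otherwise, the cohomology is already unbounded in rank one.
\end{proof}

\subsection{Examples}
Both examples are over $\bC$.
For $n=2$ and genus $1$, the first one is Serre's classical surface.

\begin{ex}\label{ex_serre}
Let $n\geq 2$.
Let $Y$ be a smooth projective curve with linearly independent classes $\eta_1,\dots,\eta_{n-1}\in H^{0,1}(Y)$.
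Let $X\to Y$ be the flat $(\bP^1)^{n-1}$-bundle with monodromy $t_i\mapsto t_i+\eta_i(\gamma)$.
Let $D$ be the sum of the divisors $D_i=\{t_i=\infty\}$.

A regular function on $U$ is an invariant polynomial in $t$ whose coefficients are holomorphic on the universal cover of $Y$.
Its top degree part $P$ has constant coefficients.
Its coefficients in the next degree have as periods the coefficients of $-\sum\eta_i\,\partial P/\partial t_i$.
By \eqref{hodge} these periods vanish, so $P$ is constant.
Hence $\cO(U)=\bC$, and $\dim H^*(U,\DR\cE)\leq C\rk\cE$ for every $\cE$.

On the other hand, $D$ is nef of numerical dimension $n-1$, so $\vol(A+mD)$ has order $m^{n-1}$ for ample $A$.
Scaling the $\eta_i$ to $0$ deforms $U$ to $Y\times\bA^{n-1}$, for which $b(mD,1)$ does have order $m^{n-1}$.

Finally, consider the monomial valuation along $\bigcap D_i$ with $v(t_i)=-i$.
It is the valuation of a boundary component $Z$ of another normal crossing compactification of $U$.
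The flat bundle $(\cO_U,d+dt_i)$ has slope $i$ along $Z$.
So the number $n-1$ in Theorem \ref{slopes} is attained.
\end{ex}

\begin{ex}\label{ex_small}
Let $(Y,o)$ be an elliptic curve and let $L$ be a non-torsion line bundle of degree $0$.
Let $X_1$ be the ruled surface which compactifies the total space of $L^{-1}$.
Let $D_1$ be its section at infinity, let $G$ be its fibre over $o$, and put $U_1:=X_1\setminus(D_1\cup G)$.
For $m\geq 1$, we have $H^0(mD_1)=\bC$, while
$$
H^0(mD_1+G)=\bigoplus_{i=0}^mH^0(Y,L^i(o))
$$
has dimension $m+1$.
Let $f\neq 0$ lie in the last summand.
For $t\neq 0$, the fibre $f^{-1}(t)\subset U_1$ is an \'etale cover of degree $m$ of $Y$ minus two points.
Pushing forward to $\bA^1$ and using the Euler characteristic formula on curves gives
$$
\chi(U_1,\DR\cE^f)=\chi(U_1)-\chi(f^{-1}(t))=2m-1.
$$

Let $X$ be the blow-up of $X_1\times X_1$ along $G\times G$, and put $U:=U_1\times U_1$.
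Let $R_m$ be the sum of the two pull-backs of $mD_1+G$, minus the exceptional divisor.
Its multiplicities are $m,m,1,1,1$.
The space $H^0(R_m)$ is the kernel of the restriction of $H^0(mD_1+G)^{\otimes 2}$ to $G\times G$.
So $h^0(R_m)=(m+1)^2-m^2=2m+1$, and $H^0(R_m)$ contains $f\otimes 1+1\otimes f$.
By the K\"unneth formula, $b(R_m,1)\geq(2m-1)^2$.
Hence no inequality $b(R,r)\leq C(r+h^0(R))$ holds for all $R$ on this pair.
\end{ex}

\appendix

\section{Reduction to the complex numbers}\label{s_field}

Slopes, de Rham Betti numbers and the spaces $H^0(X,\cO_X(L))$ are compatible with extensions of the base field.
In Theorem \ref{slopes}(2) and Proposition \ref{upper}, we may therefore assume that $k$ is algebraically closed.
We then argue as in \cite[Appendix A]{HT22}.
Choose a finitely generated subfield $k_0$ over which $X$ and the components of $D$ are defined, and fix an embedding $k_0\subset\bC$.
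Any finite set of flat bundles is defined over a finitely generated extension of $k_0$, and this extension embeds in $\bC$ over $k_0$.
The resulting complex pair does not depend on these bundles.
So both statements follow from the complex case, with the same constants.

\end{document}
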